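\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsfonts}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{thm}{section}
\numberwithin{equation}{section}

\newcommand{\CH}{{\rm CH}}
\newcommand{\Alt}{{\rm Alt}}
\newcommand{\Gal}{{\rm Gal}}
\newcommand{\Spec}{{\rm Spec\,}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sE}{{\mathcal E}}
\newcommand{\sI}{{\mathcal I}}
\newcommand{\sL}{{\mathcal L}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sT}{{\mathcal T}}
\newcommand{\sX}{{\mathcal X}}
\newcommand{\sZ}{{\mathcal Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\G}{{\mathbb G}}
\renewcommand{\P}{{\mathbb P}}
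\newcommand{\Q}{{\mathbb Q}}

\begin{document}

\title[Lefschetz Operators in Characteristic $p$]{The Hodge Conjecture Implies the Lefschetz Standard Conjecture in Characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the variational Hodge conjecture implies the standard conjectures of Lefschetz and K\"unneth type for all smooth projective varieties in positive characteristic. In particular, the Lefschetz standard conjecture over $\C$ implies it over every field. The only Hodge classes needed are determinants of the cohomology of hypersurfaces.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a smooth projective variety of dimension $d$ over an algebraically closed field, and let $L$ be the class of a hyperplane section in $\ell$-adic cohomology. Grothendieck's standard conjecture of Lefschetz type, $B(X)$, asks that the inverses of the isomorphisms $L^{d-i}:H^i(X)\to H^{2d-i}(X)$ be induced by algebraic cycles \cite{Kl1}, \cite{Kl2}. It implies that the K\"unneth projectors of $X$ are algebraic, and it is the assumption under which Bloch and Esnault \cite{BE} outline a construction of higher K\"unneth projectors for open varieties. Over $\C$ it is a case of the Hodge conjecture, and in characteristic $p$ it follows from the Tate conjecture. The two cases have no evident connection, since a variety in characteristic $p$ need not even be dominated by one which lifts \cite{vDB}. Our aim is to connect them. We prove that \emph{the variational Hodge conjecture implies $B(X)$ for every smooth projective $X$ in every positive characteristic} (Theorem \ref{thm:main}). By a theorem of Andr\'e \cite{An1}, the variational Hodge conjecture follows from $B$ over $\C$. So $B$ in characteristic $0$ implies $B$ in all characteristics.

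For abelian varieties, Milne \cite{Mi1}, \cite{Mi2} deduced the Tate conjecture over finite fields and the standard conjecture of Hodge type from the Hodge conjecture for CM abelian varieties, which has now been proved (\cite{OA}, see \cite{Mi4}). That deduction depends on the fact that abelian varieties lift. For arbitrary varieties over a finite field the K\"unneth projectors are algebraic by Katz and Messing \cite{KM}, but $B$ is open already for threefolds. We refer to \cite{Mi3} for a discussion. In characteristic $0$, Beilinson \cite{Be} and Voisin \cite{Vo} have derived $B$ from other conjectures on cycles. We know of no published result which derives it for all varieties in characteristic $p$ from a statement about complex varieties.

In section \ref{sec:det} we isolate the one consequence of the variational Hodge conjecture which we use. It says that the determinant of the cohomology of an even dimensional hypersurface is algebraic, up to a constant factor. Hypersurfaces lift, so this statement passes to characteristic $p$. There we let the hypersurface degenerate to one which contains the product of $X$ with a projective space. What remains of the cycle in the limit is a cycle on a power of a generic section $Y$ of that product, and it carries the determinant of the vanishing cohomology of $Y$.

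In section \ref{sec:finite} we contract two such cycles in all but a bounded number of variables. The result is a correspondence on a small power of $Y$, and these can all be listed, by an argument of Voisin \cite{Vo} and Fu, Laterveer and Vial \cite{FLV}. Over $\bar\F_p$ this gives an injectivity statement for numerical motives which misses hard Lefschetz by a shift of two in the degree. We remove the shift by passing to high powers of $X$, as in Deligne's proof of the Weil conjectures \cite{De1}. The last section goes from $\bar\F_p$ to arbitrary fields by a form of Andr\'e's deformation principle \cite{An1}, \cite{An2}.

The theorem is an implication between conjectures, and gives no unconditional case of $B$. We do not obtain the equality of homological and numerical equivalence in characteristic $p$, or the independence of $\ell$ of the Betti numbers of open varieties.

\section{Determinant cycles}\label{sec:det}

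Chow groups have $\Q$-coefficients. We write $H^*$ for geometric $\ell$-adic cohomology, with $\ell$ prime to the characteristic, or for Betti cohomology over $\C$. All our fields contain an algebraically closed field, and we omit Tate twists in cohomology. The trace of a correspondence is its alternating trace on $H^*$. It is an intersection number, so it vanishes if the correspondence is numerically trivial.

To \emph{average} a cycle defined over a finite extension of a field $K$ is to push it forward to $K$ and divide by the degree. This replaces its class by an average of Galois conjugates. On a power $Y^a$ we have the projector
$$\Alt=\frac1{a!}\sum_{\sigma\in S_a}{\rm sgn}(\sigma)\,\sigma,$$
and we call \emph{alternating} the cycles which it fixes. Its image on $H^i(Y)^{\otimes a}$ is the exterior power if $i$ is even and the symmetric power if $i$ is odd.

Let $Z\subset\P^r\times\P^{r'}$ be a smooth hypersurface of bidegree $(m,m)$ and of even dimension. It has no odd cohomology. Put $\beta=\dim H^*(Z)$. The image of $\Alt$ is a line
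$$\det(Z)\subset H^*(Z^\beta).$$
It lies in the middle degree, and the intersection form is nonzero on it.

\begin{defn}\label{def:det}
Hypothesis (Det) is the following assertion. For all $r,r',m$ with $r+r'$ odd, and any two smooth complex hypersurfaces $Z,Z_*\subset\P^r\times\P^{r'}$ of bidegree $(m,m)$, the line $\det(Z)\otimes\det(Z_*)$ is spanned by the class of an algebraic cycle on $Z^\beta\times Z_*^\beta$.
\end{defn}

The line in question consists of Hodge classes. Determinant classes of this kind have been studied for K3 surfaces, see \cite{Va}. The variational Hodge conjecture \cite{Gr} concerns a smooth projective family $q$ over a smooth connected complex variety. It asserts that a global section of $R^{2i}q_*\Q$ which is algebraic on one fibre is algebraic on all fibres.

\begin{lem}\label{lem:vhc}
{\rm (i)} The variational Hodge conjecture implies {\rm (Det)}.

{\rm (ii)} If {\rm (Det)} holds, then the same assertion holds over every algebraically closed field.
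\end{lem}
\begin{proof}
(i) Fix $Z_*$ and let $Z$ vary. The lines $\det(Z)$ form a local system with monodromy in $\{\pm1\}$. So $\det(Z)\otimes\det(Z_*)$ has a nonzero section on a connected \'etale cover of the space of smooth hypersurfaces. For $Z=Z_*$ this line contains the class of the correspondence $\Alt$, which is the orthogonal projector onto $\det(Z_*)$.

(ii) In characteristic $0$ this follows from the Lefschetz principle. In characteristic $p$, lift the two equations to the Witt vectors and specialize the cycle.
\end{proof}

Now let $X$ be a smooth, connected, projective variety of dimension $d\ge1$ over an algebraically closed field $k$, and let $n\ge2$ be an even integer. Embed $X$ in $\P^r$ with $r\ge 2d$, and put
\begin{gather}\label{eq:setup}
c=r-d+1,\qquad r'=n+c-d,\\
X'=X\times\P^{r'}\ \subset\ P=\P^r\times\P^{r'}.\notag
\end{gather}
Then $\dim X'=n+c$, the normal bundle $\sN$ of $X'$ has rank $c-1$, and $\dim P=n+2c-1$ is odd. We set
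$$j=\dim H^*(X')+1.$$
Let $\sI$ be the ideal of $X'$, and let $\sL=\sO_P(m,m)$. An element $(f,g)$ of
$$A=H^0(P,\sI\otimes\sL)\oplus H^0(P,\sL)$$
defines a section $(df,g)$ of the rank $c$ bundle $\sE=(\sN^\vee\oplus\sO)\otimes\sL$ on $X'$. We take $m\ge2$ so large that the following two conditions hold.
\begin{itemize}
\item[(a)] $H^0(P,\sI\otimes\sL)$ embeds the blowup $\tilde P$ of $P$ along $X'$.
\item[(b)] For every set $S$ of at most $2j$ points of $X'$, the evaluation map $A\to\bigoplus_{x\in S}\sE_x$ is surjective.
\end{itemize}
For (b), multiply generators of $\sI$ and of $\sO_P$ by forms which vanish at all points of $S$ but one. Note that $j$ does not depend on $m$.

Let $(f,g)$ be the generic point of $A$. We use three fields:
$$K_0=\overline{k(f)},\qquad K_1=k(f,g),\qquad K=K_0(g).$$
Thus $K$ is algebraic over $K_1$. Write $\P(\cdot)$ for the bundle of lines. Let $Z_2\subset\tilde P$ be the strict transform of $\{f=0\}$, and let
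$$D\subset\P(\sN),\qquad Z_1\subset\P(\sN\oplus\sO)$$
be the divisors defined by $df$ and by $(df,g)$. Finally let
$$W=\{df=0\}\subset X',\qquad Y=\{df=g=0\}\overset{\iota}{\hookrightarrow}X'.$$
By (a) and Bertini's theorem, $Z_2$ and $D$ are smooth. A section of a vector bundle is transversal to the zero section if and only if the divisor it defines in the projectivized dual bundle is smooth. So $W$ is smooth of dimension $n+1$. Its generic hypersurface section $Y$ is then smooth of dimension $n$, and therefore $Z_1$ is smooth. The varieties $Z_2$, $D$ and $W$ are defined over $K_0$.

\begin{lem}\label{lem:Y}
Put $I=\iota^*H^*(X')$, $V=\ker\iota_*\subset H^*(Y)$, and $v=\dim V$.

{\rm (i)} The map $\iota^*$ is bijective in degrees $<n$. One has $V\subset H^n(Y)$, and $H^*(Y)=V\oplus I$ is an orthogonal decomposition.

{\rm (ii)} If $m$ is large, then $v\ge j$.

{\rm (iii)} Assume $v>0$. The determinant $\chi$ of the action of $\Gal(\bar K/K)$ on $V$ has order $2$. If $\bigwedge^iV$ contains a line with character $\chi$, then $i=v$.
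\end{lem}
\begin{proof}
(i) We use the usual argument for zero loci of ample bundles \cite{So}. The variety $\P(\sN)\setminus D$ is affine of dimension $n+2c-2$, and it is a bundle of affine spaces over $X'\setminus W$. By Artin vanishing and duality, $H^i_c(X'\setminus W)=0$ for $i<n+2$. So $H^i(X')\cong H^i(W)$ for $i\le n$. The assertions now follow from the weak and hard Lefschetz theorems for $Y\subset W$, and $V$ is the vanishing cohomology of this hypersurface section.

(ii) The Euler characteristic of $Y$ is $\int_{X'}c_c(\sE)\,c(T_{X'})/c(\sE)$. This is a polynomial in $m$ whose leading term is a positive multiple of $\binom{-c}{n}m^{n+c}$. It tends to infinity, while $\dim I<j$.

(iii) As $m\ge2$, the linear system on $W$ contains a Lefschetz pencil. Its vanishing cycles span $V$. As $n$ is even, the reflection in any vanishing cycle $e$ lies in the image of $\Gal(\bar K/K)$ (\cite{SGA7}, XV, XVII, XVIII, and \cite{De2}, 4.2, 4.3; characteristic $2$ is included). The image is contained in the orthogonal group, so $\chi$ has order $2$. If $\omega\in\bigwedge^iV$ changes sign under the reflection in $e$, then $e\wedge\omega=0$. If this holds for all $e$ and $\omega\ne0$, then $i=v$.
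\end{proof}

We fix $m$ such that $v\ge j$. Let $K'/K$ be the quadratic extension defined by $\chi$.

\begin{defn}
A \emph{determinant cycle of length $a$} is a class $\delta\in\CH((Y^a\times C)_{K'})$, with $C$ smooth and projective over $K_0$, such that $\delta$ is alternating on $Y^a$, the group $\Gal(K'/K)$ acts on $\delta$ by $\chi$, and $\delta$ is not numerically trivial.
\end{defn}

\begin{prop}\label{prop:det}
Assume {\rm (Det)}. Then there exists a determinant cycle.
\end{prop}
\begin{proof}
Let $R$ be the henselization of $K[s]$ at $s=0$, and let $F$ be its fraction field. Let $Z\subset P_F$ be the hypersurface $f+sg=0$. It is smooth because $g$ is generic. Blow up $X'\times\{0\}$ in $P\times\Spec R$. The special fibre is the union of $\P(\sN\oplus\sO)$ and $\tilde P$ along $\P(\sN)$. The closure $\sZ$ of $Z$ meets these three varieties in the smooth divisors $Z_1$, $Z_2$ and $D$. So $\sZ$ is strictly semistable, with special fibre $Z_1\cup_DZ_2$.

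The open set $Z_1\setminus D$ consists of the $\nu\in\sN$ with $\langle df,\nu\rangle+g=0$. Hence the special fibre is the disjoint union of four locally closed pieces:
\begin{align}\label{eq:pieces}
\Sigma_1&=D, & \Sigma_2&=\sN|_Y,\\
\Sigma_3&=\text{an affine bundle over }X'\setminus W, & \Sigma_4&=Z_2\setminus D.\notag
\end{align}
They map respectively to $T_1=D$, $T_2=Y$, $T_3=X'$ and $T_4=Z_2$.

The sheaves of nearby cycles of $\sZ$ are $\Q_\ell$ in degree $0$ and $\Q_{\ell,D}$ in degree $1$. By \eqref{eq:pieces}, the virtual Galois module $H^*(Z)$ differs from $H^*(Y)$ by trivial modules. So $\Gal(\bar F/F)$ acts on $\det(Z)$ through the character $\chi$ of its quotient $\Gal(\bar K/K)$. Choose a smooth hypersurface $Z_*$ of bidegree $(m,m)$ over $k$. By Lemma \ref{lem:vhc} and averaging, there is a cycle $\epsilon$ on $Z^\beta\times Z_*^\beta$, defined over $F\otimes_KK'$, whose class spans $\det(Z)\otimes\det(Z_*)$. In particular $\deg(\epsilon\cdot\epsilon)\ne0$.

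We need a regular model of $Z^\beta$ on which $S_\beta$ acts (compare \cite{GS}). Locally $\sZ$ is smooth over $\Spec R[x,y]/(xy-s)$, where $x$ is an equation of $Z_1$. On the $\beta$-fold fibre power of $\sZ$ over $R$, blow up the product of the ideals $(x_i,x_{i'})$, $i<i'$. The result is covered by charts, one for each ordering of the indices, on which each $x_i$ divides the next. For the standard ordering put
$$t_0=x_1,\qquad t_i=x_{i+1}/x_i\quad(1\le i<\beta),\qquad t_\beta=y_\beta.$$
Then $y_i=t_i\cdots t_\beta$, so the chart is smooth over
$$\Spec R[t_0,\dots,t_\beta]/(t_0\cdots t_\beta-s).$$
Let $\sT$ be the product of this blowup with $Z_*^\beta$, with scalars extended to $K'$. It is a limit of smooth $K'$-varieties along \'etale maps. So a cycle class on $\sT$ acts on the Chow groups of any scheme mapping to the special fibre $\sT_0$ (\cite{Fu}, 8.1). Extend $\epsilon$ to $\sT$ and project it to the component of type ${\rm sgn}\otimes\chi$ for $S_\beta\times\Gal(K'/K)$. Call the result $\bar\epsilon$. Its cohomology class on the generic fibre is still that of $\epsilon$. By specialization,
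\begin{equation}\label{eq:nonzero}
\deg\big(\bar\epsilon\cap(\bar\epsilon\cap[\sT_0])\big)\ne0.
\end{equation}

We stratify $\sT_0$. For each index $i$ we record the piece $\Sigma_{\mu(i)}$ in which the $i$-th coordinate lies. For each pair $i,i'$ of indices with $\mu(i)=\mu(i')=1$ we record whether $x_i/x_{i'}$ is zero, infinite, or neither. The strata can be ordered so that each is open in the union of itself and its predecessors. The charts show that a stratum $S$ is a torsor under a split torus over $\prod_i\Sigma_{\mu(i)}\times Z_*^\beta$, the torus scaling the ratios which are neither zero nor infinite. So the map
$$S\longrightarrow T_S=\prod_iT_{\mu(i)}\times Z_*^\beta$$
is a composite of such a torsor, affine bundles and open immersions. It therefore induces a surjection $\CH(T_S)\to\CH(S)$. Let $\bar S\subset\sT_0\times T_S$ be the closure of its graph, with projections $p_1$ and $p_2$. By the localization sequence, $\CH(\sT_0)$ is spanned by the classes $p_{1*}(p_2^*\alpha\cap[\bar S])$, for all strata $S$ and all $\alpha\in\CH(T_S)$. Put
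$$\delta_S=p_{2*}(p_1^*\bar\epsilon\cap[\bar S])\in\CH(T_S).$$
The projection formula gives
$$\deg\big(\bar\epsilon\cap p_{1*}(p_2^*\alpha\cap[\bar S])\big)=\deg(\alpha\cdot\delta_S).$$
By \eqref{eq:nonzero}, some $\delta_S$ is not numerically trivial.

We have $T_S=Y^a\times C$, where $a$ is the number of indices with $\mu(i)=2$, and $C$ is defined over $K_0$. The permutations of these $a$ indices preserve $S$ and commute with the map to $T_S$, and so does $\Gal(K'/K)$. Hence $\delta_S$ is a determinant cycle.
\end{proof}

\section{The Lefschetz operator over $\bar\F_p$}\label{sec:finite}

We keep the notation of section \ref{sec:det}, and we assume (Det). Write
$$\varphi=\iota_*\iota^*:H^*(X')\to H^{*+2c}(X').$$
This is the product with $c_c(\sE)$, so it is a correspondence defined over $k$. We begin by listing the alternating correspondences on small powers of $Y$.

\begin{lem}\label{lem:taut}
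Let $1\le i\le j$. Let $\rho\in\CH^{in}(Y^i\times Y^i)$ be defined over $K_1$, and assume $\rho=\Alt\circ\rho\circ\Alt$. Then $\rho=\kappa\,\Alt+\Theta$, where $\kappa\in\Q$, the correspondence $\Theta$ kills $V^{\otimes i}$, and
$$\Theta\circ(\iota^*)^{\otimes i}=(\iota^*)^{\otimes i}\circ\Gamma\circ(\varphi\otimes1^{\otimes(i-1)})\circ\Alt$$
for a correspondence $\Gamma$ on $X'^i$ defined over $k$. For $i=1$ one has $\Theta=\iota^*\Gamma\iota_*$.
\end{lem}
\begin{proof}
The first step is the argument of \cite{Vo} and \cite{FLV}. Let $e\le2j$, and let $X'^{[e]}\subset X'^e$ and $Y^{[e]}\subset Y^e$ be the complements of all the diagonals. By (b), the tuples $(x_1,\dots,x_e;f,g)$ such that $(df,g)$ vanishes at every $x_i$ form a vector bundle over $X'^{[e]}$. Its generic fibre over $A$ is $Y^{[e]}$. So the restriction $\CH(X'^e)\to\CH(Y^{[e]}_{K_1})$ is surjective. By localization and induction on $e$, the group $\CH(Y^e_{K_1})$ is spanned by the classes
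$$\Delta_{\Pi*}(\gamma|_{Y^\Pi}),\qquad\gamma\in\CH(X'^{\Pi}).$$
Here $\Pi$ is the set of blocks of a partition of $\{1,\dots,e\}$, and $\Delta_\Pi:Y^\Pi\to Y^e$ is the corresponding diagonal.

Write $\rho$ in this way, with $e=2i$, and compose with $\Alt$ on both sides. A term in which two source indices or two target indices lie in one block is fixed by a transposition, so it disappears. Each remaining partition has $i-q$ blocks which join a source index to a target index, together with $q$ singletons in the source and $q$ in the target. If $q=0$, then $\gamma$ has codimension $0$, and we get a multiple of $\Alt$. If $q\ge1$, then up to permutations the term is
$$\big((\iota^*)^{\otimes q}\otimes1\big)\circ\gamma_Y\circ\big(\iota_*^{\otimes q}\otimes1\big).$$
Here $\gamma_Y$ is the correspondence on $X'^q\times Y^{i-q}$, relative to $Y^{i-q}$, which is defined by $\gamma$. This term kills $V^{\otimes i}$. Its composite with $(\iota^*)^{\otimes i}$ is $(\iota^*)^{\otimes i}\circ\gamma_{X'}\circ(\varphi^{\otimes q}\otimes1)$, where $\gamma_{X'}$ is the analogous correspondence on $X'^q\times X'^{i-q}$.
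\end{proof}

Let $\delta\in\CH((Y^a\times C)_{K'})$ be a determinant cycle of minimal length. We may assume $C$ connected and $\delta$ homogeneous. Choose $\delta'$ of complementary dimension with $\deg(\delta\cdot\delta')=1$. After averaging and projecting, $\delta'$ is a determinant cycle as well.

\begin{lem}\label{lem:rho}
One has $a\ge v$. For $1\le i\le v$ there is a correspondence $\rho_i=\Alt\circ\rho_i\circ\Alt$ in $\CH^{in}(Y^i\times Y^i)$, defined over $K_1$, with the following properties.

{\rm (i)} It has trace $1$, and it preserves $V^{\otimes i}$ and $I^{\otimes i}$.

{\rm (ii)} Its trace on $V^{\otimes i}$ is $\binom{a-i}{v-i}/\binom av$.

{\rm (iii)} It is zero on $I^{\otimes i}$ if $i>a-v$.

{\rm (iv)} The composite $\iota_*\circ\rho_1$ is numerically trivial.
\end{lem}
\begin{proof}
For $J\subset\{1,\dots,a\}$, let $\delta_J$ be the component of the class of $\delta$ which lies in $V$ at the indices in $J$ and in $I$ at the other indices. The group $\Gal(\bar K/K)$ acts trivially on $I$ and on $H^*(C)$. So Lemma \ref{lem:Y} (iii) shows that $\delta_J=0$ unless $|J|=v$. In particular $a\ge v$. The same holds for $\delta'$. As $V$ and $I$ are orthogonal,
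$$1=\sum_{|J|=v}\langle\delta_J,\delta'_J\rangle.$$
All terms are equal, since both cycles are alternating.

Pull back $\delta'$ and $\delta$ to $Y^i\times Y^i\times(Y^{a-i}\times C)$, using the source copy of $Y^i$ for $\delta'$ and the target copy for $\delta$. Intersect them and push forward to $Y^i\times Y^i$. Call the result $\rho_i$. Its intersection number with the diagonal is $1$. The pair $(\delta'_{J'},\delta_J)$ contributes to its class only if $J$ and $J'$ agree outside $\{1,\dots,i\}$. It acts on $V^{\otimes i}$ only if $J'$ contains $\{1,\dots,i\}$, and on $I^{\otimes i}$ only if $J'$ is disjoint from $\{1,\dots,i\}$. In both cases $J=J'$, because $|J|=|J'|$. This gives (i), (ii) and (iii).

The pushforward of $\delta$ to $X'\times Y^{a-1}\times C$ is numerically trivial, for otherwise it would be a determinant cycle of length $a-1$. This gives (iv). Finally we average $\rho_i$ down to $K_1$. All four properties persist, since $\Gal(\bar K/K_1)$ preserves $V$ and $I$.
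\end{proof}

\begin{lem}\label{lem:bound}
One has $a-v<j$.
\end{lem}
\begin{proof}
Write $\rho_1=\kappa\Delta+\iota^*\Gamma\iota_*$ as in Lemma \ref{lem:taut}. Its trace on $V$ is $v/a$, so $\kappa=1/a$. Put $e=a\rho_1$. Then $e^2-e=a\,\iota^*\Gamma\iota_*e$ is numerically trivial, by Lemma \ref{lem:rho} (iv). So all positive powers of $e$ have trace $a$. Since $e$ is the identity on $V$, they all have trace $a-v$ on $I$. It follows that $a-v$ is the multiplicity of the eigenvalue $1$ on the even part of $I$, minus its multiplicity on the odd part. Thus $a-v\le\dim I<j$.
\end{proof}

We now apply Lemma \ref{lem:taut} to $\rho_j$, which is defined because $j\le v$. By Lemma \ref{lem:rho} (ii), the constant $\kappa$ is not zero. By Lemma \ref{lem:rho} (iii) and Lemma \ref{lem:bound}, $\rho_j$ vanishes on $I^{\otimes j}$. After rescaling $\Gamma$ we obtain the identity
\begin{equation}\label{eq:key}
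(\iota^*)^{\otimes j}\circ\Alt=(\iota^*)^{\otimes j}\circ\Gamma\circ(\varphi\otimes1^{\otimes(j-1)})\circ\Alt
\end{equation}
on $H^*(X')^{\otimes j}$, with $\Gamma$ algebraic and defined over $k$.

For the rest of the section, $k=\bar\F_p$. The K\"unneth projectors $\pi^i$ are then algebraic \cite{KM}, and we have homological motives $h^i(X)$. We use the following results of Jannsen \cite{Ja}. The numerically trivial endomorphisms of a homological motive form a nilpotent ideal. Hence idempotents lift from numerical to homological motives, and a morphism which is invertible modulo numerical equivalence is invertible. With the usual change of signs in the commutativity constraint, numerical motives form a semisimple Tannakian category, in which $h^i(X)$ has rank $\dim H^i(X)$.

\begin{prop}\label{prop:shift}
For every smooth, connected, projective $X$ over $\bar\F_p$ and every odd $i\ge1$, there is a monomorphism of numerical motives
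$$\bigoplus_{l\le i,\ l\ \rm odd}h^l(X)(*)\ \longrightarrow\bigoplus_{l\le i+2,\ l\ \rm odd}h^l(X)^\vee(*),$$
where $(*)$ denotes a Tate twist depending on the summand.
\end{prop}
\begin{proof}
We may assume $d\ge1$. Take $n=i+1$. We claim that
$$\varphi:h^i(X')\to h^{i+2c}(X')(c)$$
is a monomorphism of numerical motives. Lift a projector onto its kernel to an idempotent $u$ of the homological motive $h^i(X')$. Then $\varphi u$ is numerically trivial. The map $\iota^*$ preserves degrees and is injective on $H^i(X')$, so \eqref{eq:key} remains true with $\pi^i$ in place of $\iota^*$. Composing with $u^{\otimes j}$, we find that
$$\Alt\circ u^{\otimes j}=(\pi^i)^{\otimes j}\circ\Gamma\circ(\varphi u\otimes u^{\otimes(j-1)})\circ\Alt$$
is numerically trivial. Since $i$ is odd, the left side is a projector onto the $j$-th symmetric power of $uH^i(X')$, which lies in a single degree. Its trace is zero, so $u=0$. This proves the claim.

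Recall that $X'=X\times\P^{r'}$, with $r'>n$. Up to twists, $h^i(X')$ is the sum of the $h^l(X)$ with $l\le i$ odd. Similarly $h^{i+2c}(X')$ is a sum of motives $h^l(X)$, each taken at most once, with $l$ odd and
$$l\ge i+2c-2r'=2d-i-2$$
by \eqref{eq:setup}. Poincar\'e duality finishes the proof.
\end{proof}

The shift from $i$ to $i+2$ does not depend on $X$, so we can remove it by taking powers. Fix $X$ and an elliptic curve $E$. Choose a fibre functor over $\bar\Q$ on the category of numerical motives generated by $X$ and $E$, which contains $\Q(1)$. Let $G$ be its group of automorphisms. It is reductive, though possibly not connected.

\begin{lem}\label{lem:power}
Let $\lambda:\G_m\to G$ be a central cocharacter which acts trivially on $\Q(1)$. Then $\lambda$ acts trivially on $\det h^l(X)$ for all $l$.
\end{lem}
\begin{proof}
For a product $T$ of copies of $X$ and $E$, put
$$Q_T(t,\tau)=\sum_l{\rm Tr}\big(\lambda(\tau)\,|\,h^l(T)\big)\,t^l,$$
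where the traces are the ordinary ones on the fibre functor. This is a polynomial in $t$ and $\tau^{\pm1}$ with nonnegative coefficients, and it is multiplicative in $T$. Let $Q_T^{\rm odd}$ be its part of odd degree in $t$.

Take real numbers $0<t<1$ and $\tau>0$. For each odd $i$, Proposition \ref{prop:shift} gives an inequality between traces of $\lambda(\tau)$. Multiply it by $(1-t^2)t^{i+2}$ and sum over $i$. The result is
$$t^2\,Q_T^{\rm odd}(t,\tau)\le Q_T^{\rm odd}(t,\tau^{-1}).$$
Apply this to $T=X^N\times E$. The even and odd parts of $Q_E$ are both positive. So the ratio $Q_T^{\rm odd}/Q_X^N$, at either of the points $(t,\tau^{\pm1})$, lies between two positive constants independent of $N$. Taking $N$-th roots and letting $N\to\infty$ gives $Q_X(t,\tau)\le Q_X(t,\tau^{-1})$. Replacing $\tau$ by $\tau^{-1}$ gives equality. Hence the weights of $\lambda$ on $h^l(X)$ are symmetric about $0$, and their sum vanishes.
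\end{proof}

\begin{thm}\label{thm:finite}
Assume {\rm (Det)}. Then $B(X)$ holds for every smooth projective variety $X$ over $\bar\F_p$.
\end{thm}
\begin{proof}
Let $l<d$. Consider the homological motive of rank one
$$M=\det\big(h^{2d-l}(X)(d-l)\big)\otimes\det\big(h^l(X)\big)^{-1}.$$
It has weight $0$, so the weight cocharacter $w$ acts trivially on it. Twice any central cocharacter of $G$ is the sum of a multiple of $w$ and a cocharacter as in Lemma \ref{lem:power}. So the character of $G$ defined by $M$ is trivial on the identity component of the centre. As $G$ is reductive, this character has finite order $N$. Thus $M^{\otimes N}$ is isomorphic to the unit object $\mathbf 1$, first as a numerical motive, and hence as a homological motive.

The determinant of $L^{d-l}:h^l(X)\to h^{2d-l}(X)(d-l)$ is a morphism $\mathbf 1\to M$. By the hard Lefschetz theorem \cite{De2}, it is nonzero in cohomology. Its $N$-th tensor power is then a nonzero element of ${\rm End}(\mathbf 1)=\Q$. So the determinant is not numerically trivial. It follows that $L^{d-l}$ is an isomorphism of numerical motives, and hence of homological motives. This is $B(X)$.
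\end{proof}

\section{Other ground fields}

We increase the transcendence degree one step at a time. The idea is that of Andr\'e's deformation principle \cite{An1}, \cite{An2}. We give the details, because we need families with singular fibres, and in characteristic $p$ we cannot appeal to the semisimplicity of homological motives.

We use the following facts (\cite{Kl1}, section 2, and \cite{Kl2}, section 4). The conjecture $B(X)$ does not depend on the ample class $L$. It implies that the K\"unneth projectors are algebraic, and so is the operator $\Lambda(L)$ which completes $L$ and the grading to an $\mathfrak{sl}_2$-triple. It holds as soon as there is, for each $l<d$, some algebraic correspondence inducing an isomorphism $H^{2d-l}(X)\to H^l(X)$.

Let $k$ be an algebraically closed field. Let $q:T\to C$ be a surjective morphism from a smooth, connected, projective variety to a smooth projective curve. Let $\eta$ be the product with the class of a fibre. By the decomposition theorem \cite{BBD}, we may write $Rq_*\Q_\ell[\dim T]=\bigoplus_a\sP^a[-a]$ with $\sP^a$ perverse and semisimple. Then
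\begin{equation}\label{eq:bigrading}
H^*(T)=\bigoplus_{a}\ \bigoplus_{b=-1}^1H^{a,b},\qquad H^{a,b}=H^b(C,\sP^a).
\end{equation}
By semisimplicity, $\eta$ maps $H^{a,-1}$ isomorphically onto $H^{a,1}$. So $\ker\eta$ is the sum of the terms with $b\ge0$. This is also the space of classes which vanish on the geometric generic fibre.

\begin{lem}\label{lem:regular}
Assume $B(T)$. Let $\sA$ be the $\Q_\ell$-span of the algebraic correspondences of degree $-2$ on $H^*(T)$. Then $\eta\in\eta\sA\eta$.
\end{lem}
\begin{proof}
Let $L$ be ample on $T$. Then $L=L_0+L_1+L_2$, where $L_i$ has bidegree $(2-i,i)$ for \eqref{eq:bigrading}. The operators $L_0$ and $\eta$ commute. By the relative hard Lefschetz theorem, they belong to commuting $\mathfrak{sl}_2$-triples for the gradings by $a$ and by $b$. Let $\Lambda_0$ and $\Lambda_\eta$ be the lowering operators. Then $L_0+\eta$ has the hard Lefschetz property, and $\Lambda(L_0+\eta)=\Lambda_0+\Lambda_\eta$. Since $\Lambda_0$ preserves $b$,
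$$\eta\,\Lambda(L_0+\eta)\,\eta=\eta\Lambda_\eta\eta=\eta.$$

For every integer $x\ge1$ the class $L+x^2\eta$ is ample, so $\Lambda(L+x^2\eta)\in\sA$. Conjugating by the operator which is $x^{-b}$ on $H^{a,b}$, we find
$$x^2\,\eta\,\Lambda(L+x^2\eta)\,\eta=\eta\,\Lambda(L_0+\eta+x^{-1}L_1+x^{-2}L_2)\,\eta.$$
The right side is a rational function of $x^{-1}$, which is regular at $x^{-1}=0$ with value $\eta$. It lies in the linear subspace $\eta\sA\eta$ for infinitely many $x$, hence also at $x^{-1}=0$.
\end{proof}

\begin{prop}\label{prop:fields}
Suppose that $B$ holds for all smooth projective varieties over $k$. Then it holds for all smooth projective varieties over $\overline{k(t)}$.
\end{prop}
\begin{proof}
Such a variety $X$ is the geometric generic fibre of a smooth polarized family $\sX\to U$, where $U$ is an affine open subset of a smooth projective curve $C$ over $k$. Put $\sZ=\sX\times_U\sX$. The inverses of $L^{d-l}$ on the fibres of $\sX$ define a global section $\theta$ of the local system $H^{2l}(\sZ_s)$. By assumption, $\theta_s$ is algebraic for every closed point $s\in U$.

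By \cite{dJ} there is a smooth projective $q:T\to C$ with an alteration $\psi:q^{-1}(U)\to\sZ$. Shrink $U$ so that the sheaves $R^iq_*\Q_\ell$ are lisse on it. By \eqref{eq:bigrading}, the section $\psi^*\theta$ of $R^{2l}q_*\Q_\ell$ over $U$ comes from a class $y\in H^{2l}(T)$. Fix $s\in U$ and a cycle on $\sZ_s$ with class $\theta_s$. View it as a cycle on the smooth variety $\sZ$. Its refined pullback by $\psi$ is a cycle supported on $q^{-1}(s)$, and its class on $T$ is $\eta y$. So $\eta y$ is algebraic.

By Lemma \ref{lem:regular}, we have $\eta y=\eta y'$ for a $\Q_\ell$-linear combination $y'$ of algebraic classes. Then $y$ and $y'$ agree on the geometric generic fibre. Applying $\psi_*$, we see that the inverse of $L^{d-l}$ on $X$ is a $\Q_\ell$-linear combination of algebraic classes on $X\times X$. Invertibility is a Zariski open condition on the coefficients. So some $\Q$-linear combination also induces an isomorphism $H^{2d-l}(X)\to H^l(X)$.
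\end{proof}

\begin{thm}\label{thm:main}
Each of the following statements implies the next.
\begin{itemize}
\item[(1)] The Hodge conjecture.
\item[(2)] The conjecture $B(X)$ for all smooth projective $X$ over $\C$.
\item[(3)] The variational Hodge conjecture.
\item[(4)] Hypothesis {\rm (Det)}.
\item[(5)] For every smooth projective $X$ over an algebraically closed field of characteristic $p>0$, and every $\ell\ne p$, the conjecture $B(X)$ holds and the K\"unneth projectors of $X$ are algebraic.
\end{itemize}
\end{thm}
\begin{proof}
The first implication holds because the inverse of $L^{d-i}$ is a morphism of Hodge structures. The second is \cite{An1}, Th\'eor\`eme 0.5, since under (2) motivated classes are algebraic. The third is Lemma \ref{lem:vhc}. For the last, note that $X$ is defined over an algebraically closed field of finite transcendence degree over $\bar\F_p$. Apply Theorem \ref{thm:finite}, and then Proposition \ref{prop:fields} repeatedly.
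\end{proof}

We finish by returning to open varieties. The construction of higher K\"unneth projectors outlined in \cite{BE}, section 2, starts from an algebraic retraction of the restriction to a linear section. It is guided by Beilinson's suggestion that classes of degree $n$ should come by correspondence from dimension $n$. In characteristic $p$ this input now follows from a statement over $\C$.

\begin{cor}
Assume one of the statements {\rm (1)--(4)} of Theorem \ref{thm:main}. Let $U$ be open in a smooth projective variety $X$ of dimension $d$ in characteristic $p$. Let $i:Y\hookrightarrow X$ be a smooth linear section of dimension $n<d$. Then $i^*:H^n(X)\to H^n(Y)$ has an algebraic left inverse. In particular, there is a cycle on $Y\times U$ which maps $H^n(Y)$ onto the image of $H^n(X)$ in $H^n(U)$.
\end{cor}
\begin{proof}
Since $i_*i^*=L^{d-n}$, the composite of $i_*$ with the inverse of $L^{d-n}$ is a left inverse of $i^*$. Restrict it to $Y\times U$.
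\end{proof}

\begin{rmk}
Read backwards, Theorem \ref{thm:main} says the following. If a single K\"unneth projector in positive characteristic fails to be algebraic, then one of the Hodge classes $\det(Z)\otimes\det(Z_*)$ of Definition \ref{def:det} is a counterexample to the Hodge conjecture.
\end{rmk}

\end{document}
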